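\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,esint,hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\sfd}{\mathsf d}
\newcommand{\sfg}{\mathsf g}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\ve}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\RCD}{\mathsf{RCD}}
\newcommand{\CD}{\mathsf{CD}}
\newcommand{\MCP}{\mathsf{MCP}}
\newcommand{\Geo}{\mathrm{Geo}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\ee}{\mathrm e}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

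\begin{document}

\title[Measure contraction in non-collapsed spaces]
{Measure contraction implies the Riemannian curvature dimension condition in non-collapsed spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the directional Bishop--Gromov inequality characterizes lower Ricci curvature bounds in non-collapsed singular spaces. If the Hausdorff measure $\cH^N$ has the measure contraction property $\MCP(K,N)$, even just locally, and tangent cones are almost everywhere euclidean, then the space is $\RCD(K,N)$.
With no assumption on tangent cones, we show that non-collapsed $\MCP(K,N)$ and $\CD(K,N)$ spaces are rectifiable. Neither result assumes that geodesics do not branch.
\end{abstract}

\maketitle

\section{Introduction}

Fix $K\in\R$ and $N\in(1,\infty)$, and let $\cH^N$ be the $N$-dimensional Hausdorff measure. A metric measure space has the measure contraction property $\MCP(K,N)$ if sets can be shrunk to any point, along geodesics, without losing measure faster than in the model space of dimension $N$ and Ricci curvature $K$. We write $\MCP_{loc}(K,N)$ when this is required only near each point (Definition \ref{D:MCP}). It is the weakest of the usual synthetic lower Ricci bounds. The strongest one is $\RCD(K,N)$, which asks for the curvature dimension condition $\CD(K,N)$ of Lott--Villani \cite{LV} and Sturm \cite{St} and for the Sobolev space $W^{1,2}$ to be Hilbert.

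Our main result says that the two notions agree for non-collapsed spaces with euclidean tangent cones.

\begin{theorem}\label{T:main}
For a metric measure space $(X,\sfd,\cH^N)$ the following are equivalent:
\begin{enumerate}
\item it satisfies $\MCP_{loc}(K,N)$, and at $\cH^N$-a.e.\ point some tangent cone is a euclidean space;
\item it is an $\RCD(K,N)$ space.
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{itemize}
\item A directional form of volume comparison was discussed as a possible definition of lower Ricci bounds by Cheeger--Colding \cite[Appendix 2]{CC}. The condition $\MCP(K,N)$ is due to Ohta \cite{Oh} and Sturm \cite{St}, who showed that on a \emph{smooth} $N$-dimensional Riemannian manifold it is equivalent to $\mathrm{Ric}\geq K$; see Han \cite{Han} for weighted manifolds with boundary. The smooth proof reads the Ricci tensor off a Taylor expansion of the volume element. To our knowledge the equivalence was not known for singular spaces, even for Alexandrov spaces.
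\item In general $\MCP$ is much weaker than $\CD$. The Heisenberg group satisfies $\MCP(0,5)$ and no $\CD$ condition \cite{Ju}. Under $\MCP$ the local-to-global property \cite{St}, the splitting theorem \cite{KR} and the L\'evy--Gromov inequality \cite{CS} all fail.
\item Our starting point is the work of Cavalletti--Mondino \cite{CM20}. They deduce an almost euclidean isoperimetric inequality from a local $\CD$ condition, an upper bound on the volume density and a lower bound on the volume. We go in the opposite direction. From finite density and volume comparison we obtain an almost euclidean inequality of isoperimetric type at small scales (Proposition \ref{P:LSI}), and from that inequality we recover the curvature dimension condition.
\end{itemize}
\end{remark}

Theorem \ref{T:main} makes the theory of $\RCD$ spaces available under volume comparison alone. Here are some consequences. We denote by $\mathrm{Vol}_{K,N}(r)$ the volume of the model ball of radius $r$, by $\omega_N$ that of the euclidean unit ball, and by $\bar r=\bar r_{K,N}$ the reference radius fixed in \cite{CM20}.

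\begin{corollary}\label{C:cons}
Let $(X,\sfd,\cH^N)$ satisfy condition $(1)$ of Theorem \ref{T:main}. Then:
\begin{enumerate}
\item $\MCP(K,N)$ holds globally, and an open subset of $X$ of full measure is a topological manifold.
\item If $K>0$, the L\'evy--Gromov inequality holds. If $K=0$ and $X$ contains a line, then $X$ splits off a factor $\R$ isometrically.
\item If $\cH^N(B_{\bar r}(\bar x))\geq(1-\eta)\mathrm{Vol}_{K,N}(\bar r)$, and $\eta,\delta$ are small in terms of $K,N$, then every set $E\subset B_\delta(\bar x)$ of finite perimeter satisfies
\[
\mathsf P(E)\geq N\omega_N^{1/N}\big(1-C_{K,N}(\delta+\eta)\big)\,\cH^N(E)^{\frac{N-1}{N}}.
\]
\end{enumerate}
\end{corollary}

Theorem \ref{T:main} comes from two more general statements, in which the reference measure $\mm$ is arbitrary. Under $\MCP_{loc}(K,N)$ the density
\begin{equation}\label{E:theta}
\theta(z):=\lim_{r\downarrow0}\frac{\mm(B_r(z))}{\omega_Nr^N}\in(0,\infty]
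\end{equation}
exists at every point. The first statement describes the set where it is finite, and applies to spaces of Finsler type as well.

\begin{theorem}\label{T:rect}
Let $(X,\sfd,\mm)$ satisfy $\MCP_{loc}(K,N)$, and suppose that $Z:=\{\theta<\infty\}$ has positive measure. Then $N$ is an integer, $Z$ is countably $N$-rectifiable, and $\mm\llcorner Z=\theta\,\cH^N\llcorner Z$. At $\mm$-a.e.\ point of $Z$ the tangent cone of $X$ is unique and is an $N$-dimensional normed space.
\end{theorem}

\begin{theorem}\label{T:RCD}
Let $(X,\sfd,\mm)$ be infinitesimally Hilbertian and satisfy $\MCP_{loc}(K,N)$. If $\theta<\infty$ $\mm$-a.e., then $(X,\sfd,\mm)$ is an $\RCD(K,N)$ space and $\mm$ is a constant multiple of $\cH^N$.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item Since $\CD(K,N)$ implies $\MCP(K,N)$ \cite{Ra}, Theorem \ref{T:rect} shows that every $\CD(K,N)$ space with $\mm=\cH^N$ is rectifiable. The closest earlier result we know is due to Magnabosco--Rossi \cite{MR}. They prove the rectifiability of non-collapsed $\MCP(K,N)$ spaces assuming, among other things, that tangent cones are almost everywhere unique.
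\item The Heisenberg group is infinitesimally Hilbertian and has $\theta\equiv\infty$ for $N=5$. So the assumption on the density cannot be removed from either theorem.
\item Normed spaces show that the Hilbertian assumption is needed in Theorem \ref{T:RCD}. We do not know whether $\CD(K,N)$ still holds without it.
\end{enumerate}
\end{remark}

Alexandrov spaces have euclidean tangent cones almost everywhere \cite{BGP}, so Theorem \ref{T:main} applies to them. In the next statement $K$ is unrelated to the lower bound on sectional curvature.

\begin{corollary}\label{C:Alex}
Let $(X,\sfd)$ be an Alexandrov space of dimension $N\geq2$ with curvature bounded below. Then $(X,\sfd,\cH^N)$ satisfies $\MCP(K,N)$ if and only if it satisfies $\RCD(K,N)$.
\end{corollary}

Curvature $\geq k$ implies $\MCP((N-1)k,N)$ \cite{KS,Oh}. We thus obtain, as a special case, a new proof of the theorem of Petrunin \cite{Pe} and Zhang--Zhu \cite{ZZ} that such spaces satisfy $\CD((N-1)k,N)$.

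\subsection*{Outline of the argument and plan of the paper}
The condition $\MCP$ concerns transport towards one point, while $\CD$ concerns transport between two diffuse measures. In a smooth manifold one passes from the first to the second by Jacobi fields. Here no second order calculus is available, and we replace it by an entropy count.

Couple two random points $x$ and $z$ by optimal transport blurred at scale $\sqrt\ve$. The difference between the entropies of $x$ and $z$ equals the difference between the two conditional entropies, and we estimate these separately. Given $z$, the point $x$ cannot be too spread out, by Bishop's inequality for the exponential map at $z$. Given $x$, the point $z$ cannot be too concentrated, by an almost euclidean logarithmic Sobolev inequality. Each estimate contains the term $\frac N2\log\ve+\log\theta(z)$, and the two terms cancel. What remains depends on the conditional variance of $\nabla\sfd^2(x,\cdot)(z)$. For a Gibbs coupling this variance is controlled, with the sharp constant, by the Laplacian comparison for $\sfd^2$.

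Several tools are borrowed. The logarithmic Sobolev inequality is proved by the transport method of Cordero-Erausquin \cite{CE}, applied to a positive matrix field with controlled divergence as in Serre \cite{Se}. Our regularized midpoints are a variant of the barycenters of Chizat \cite{Chi}. In $\R^N$, the relation between conditional covariances and Hessians of entropic potentials was exploited by Chewi--Pooladian \cite{CP}. Adding two first order inequalities at a midpoint follows Daneri--Savar\'e \cite{DS}.

Section \ref{S:prel} collects the background. Section \ref{S:structure} contains the proof of Theorem \ref{T:rect} and the three estimates just mentioned. The remaining results are proved in Section \ref{S:proof}.

\section{Preliminaries}\label{S:prel}

By a metric measure space $(X,\sfd,\mm)$ we mean a complete, locally compact, geodesic metric space with more than one point, together with a Radon measure of full support. Closed balls are then compact. We write $\Geo(X)$ for the set of constant speed minimizing geodesics $\gamma:[0,1]\to X$, $\ell(\gamma)$ for the length, and $\ee_t(\gamma):=\gamma_t$. We also set
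\[
\sfd_x:=\sfd(x,\cdot),\qquad c_x:=\tfrac12\sfd_x^2 .
\]

\subsection{Curvature conditions}
Put $\kappa:=K/(N-1)$, and let $\mathrm s_\kappa$ solve $\mathrm s''+\kappa\,\mathrm s=0$ with $\mathrm s(0)=0$ and $\mathrm s'(0)=1$. For $\kappa\ell^2<\pi^2$ define
\[
\varsigma_t(\ell):=t\left(\frac{\mathrm s_\kappa(t\ell)}{\mathrm s_\kappa(\ell)}\right)^{N-1},\qquad \varsigma_t(0):=t^N.
\]
The product formula $\mathrm s_\kappa(\ell)=\ell\prod_{j\geq1}\big(1-\kappa\ell^2/(j\pi)^2\big)$ gives, for either sign of $K$,
\begin{equation}\label{E:coeff}
\begin{gathered}
\varsigma_t(\ell)\geq t^Ne^{-|K|\ell^2/6},\qquad
\lim_{t\downarrow0}t^{-N}\varsigma_t(\ell)\geq e^{K\ell^2/6},\\
\partial_t\varsigma_t(\ell)\big|_{t=1}\leq N-K\ell^2/3.
\end{gathered}
\end{equation}

\begin{definition}\label{D:MCP}
A bounded open set $\Omega$ with $\kappa\,\mathrm{diam}(\Omega)^2<\pi^2$ is \emph{admissible} if for every $x\in\Omega$ there is a measure $\Pi_x$ on $\Geo(X)$, concentrated on $\{\gamma_0=x\}$, such that $(\ee_1)_\sharp\Pi_x=\mm\llcorner\Omega$ and
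\begin{equation}\label{E:MCP}
(\ee_t)_\sharp\big(\varsigma_t(\ell(\gamma))\,\Pi_x\big)\leq\mm\qquad\text{for all }t\in(0,1].
\end{equation}
The space satisfies $\MCP_{loc}(K,N)$ if it is covered by admissible sets.
\end{definition}

Open subsets of admissible sets are admissible, and the condition $\MCP(K,N)$ of \cite{Oh} implies $\MCP_{loc}(K,N)$. If $B_R(x)$ is admissible, then
\begin{equation}\label{E:BG}
\mm(B_{tR}(x))\geq e^{-|K|R^2/6}\,t^N\,\mm(B_R(x))\qquad\text{for }t\in(0,1].
\end{equation}
Hence $\mm$ is locally doubling, and the limit \eqref{E:theta} exists and is positive.

For a probability measure $\mu$ of bounded support let $\Ent(\mu):=\int\rho\log\rho\,d\mm$ if $\mu=\rho\,\mm$, and $\Ent(\mu):=+\infty$ otherwise. Set
\[
U_N(\mu):=\exp\big(-\Ent(\mu)/N\big).
\]
On the measures supported in a given compact set, $\Ent$ is convex, bounded below and weakly lower semicontinuous. We denote by $W_2$ the quadratic Wasserstein distance.

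Let $\lip f(z):=\limsup_{y\to z}|f(y)-f(z)|/\sfd(y,z)$. The Cheeger energy is the $L^2$-relaxation of $f\mapsto\int(\lip f)^2d\mm$. It equals $\int|Df|^2d\mm$, where $|Df|$ is the minimal weak upper gradient \cite{AGS}. The space is \emph{infinitesimally Hilbertian} if this energy is a quadratic form; in that case $|Df|^2$ satisfies the parallelogram identity $\mm$-a.e.\ \cite{Gi15}.

We will recognize $\RCD$ spaces by the following known criterion.

\begin{theorem}[\cite{EKS,CMi,Li}]\label{T:EKS}
Let $(X,\sfd,\mm)$ be infinitesimally Hilbertian. Suppose that every point has a neighbourhood with the following property. If $(\mu_t)_{t\in[0,1]}$ is a $W_2$-geodesic whose endpoints have finite entropy and are supported in that neighbourhood, then $a(t):=U_N(\mu_t)$ is positive and continuous, and
\begin{equation}\label{E:CDe}
a''\leq-\frac KN\,W_2^2(\mu_0,\mu_1)\,a
\end{equation}
in the sense of distributions. Then $(X,\sfd,\mm)$ is an $\RCD(K,N)$ space.
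\end{theorem}

Indeed, the assumption is the local form of the strong $\CD^e(K,N)$ condition. It implies the global one and then $\RCD^*(K,N)$ by \cite[Theorems 3.14 and 3.17]{EKS}. The latter is equivalent to $\RCD(K,N)$ by \cite{CMi}, and by \cite{Li} when $\mm$ is infinite.

\subsection{Differentiation of Lipschitz functions}
From now on $(X,\sfd,\mm)$ satisfies $\MCP_{loc}(K,N)$. Let $B_R(x)$ be admissible with $R\leq1$, let $g$ be an upper gradient of $f$, and let $p>N$. Integrating along the geodesics of $\Pi_x$, and using H\"older's inequality and \eqref{E:MCP}, we get
\[
\fint_{B_R(x)}|f-f(x)|\,d\mm\leq C_K R\int_0^1t^{-N/p}\,dt\;\Big(\fint_{B_R(x)}g^p\,d\mm\Big)^{1/p}.
\]
So a local Poincar\'e inequality holds, and Cheeger's differentiation theorem \cite{Ch} applies. Up to a null set, $X$ is a countable disjoint union of Borel sets $U$, each with a Lipschitz \emph{chart} $F:X\to\R^k$, where $k$ may depend on $U$. For every Lipschitz function $f$ and a.e.\ $z\in U$ there is a unique linear form $df(z)$ with
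\[
f(y)-f(z)=df(z)\big(F(y)-F(z)\big)+o(\sfd(y,z))\qquad\text{as }y\to z.
\]
By De Philippis--Marchese--Rindler \cite{DMR},
\begin{equation}\label{E:DMR}
F_\sharp(\mm\llcorner U)\ll\cL^k .
\end{equation}

For a.e.\ $z\in U$ the formula $\|\xi\|_z^*:=\lip(\xi\circ F)(z)$ defines a norm on linear forms, and $\lip f(z)=\|df(z)\|_z^*$. Let $\|\cdot\|_z$ be the dual norm on $\R^k$. Testing with a finite net of forms shows that
\begin{equation}\label{E:upper}
\|F(y)-F(z)\|_z\leq\sfd(y,z)+o(\sfd(y,z)).
\end{equation}
The set of pairs $(x,z)$ such that $\sfd_x$ is differentiable at $z$ is Borel, and the differential is a Borel function on it. By Fubini's theorem,
\begin{equation}\label{E:Fubini}
\text{for a.e.\ $z$, the function $\sfd_x$ is differentiable at $z$ for a.e.\ $x$.}
\end{equation}

Since our Poincar\'e exponent exceeds $N$, the next fact needs a short proof.

\begin{lemma}\label{L:lip}
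If $f$ is Lipschitz with compact support, then $|Df|=\lip f$ a.e. Consequently, $(X,\sfd,\mm)$ is infinitesimally Hilbertian if and only if $\|\cdot\|_z$ is euclidean for a.e.\ $z$.
\end{lemma}

\begin{proof}
Let $g:=|Df|$, and let $L$ be the Lipschitz constant of $f$. We always have $g\leq\lip f$. Let $z$ be a Lebesgue point of $g$, fix $a\in(0,1)$, and take $y$ at a small distance $r$ from $z$. Restrict $\Pi_y$ to $\{\gamma_1\in B_{ar}(z)\}$ and normalize it to a probability $\Pi$. By \eqref{E:MCP} and doubling,
\[
(\ee_t)_\sharp\Pi\leq \frac{C(a)}{\mm(B_{3r}(z))}\,\mm\llcorner B_{3r}(z)\qquad\text{for }t\in[a,1].
\]
So $\Pi$ is a test plan on $[a,1]$, and $g$ is an upper gradient of $f$ along $\Pi$-a.e.\ curve on that interval. Since $\sfd(y,\gamma_a)\leq2ar$ and $\sfd(z,\gamma_1)\leq ar$, we obtain
\[
\frac{|f(y)-f(z)|}{r}\leq3aL+(1+a)\Big(g(z)+C(a)\fint_{B_{3r}(z)}|g-g(z)|\,d\mm\Big).
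\]
Letting $r\to0$ and then $a\to0$ gives $\lip f(z)\leq g(z)$.

If the space is infinitesimally Hilbertian, apply the parallelogram identity to cut-offs of the functions $\xi\circ F$ with $\xi$ rational. This shows that $\|\cdot\|_z^*$ is a.e.\ euclidean. Conversely, if these norms are euclidean, then $\int(\lip f)^2d\mm$ is a quadratic form, and so is its relaxation.
\end{proof}

\section{Geometry at points of finite density}\label{S:structure}

\subsection{Rectifiability}
At a point of finite density, the geodesics of a fixed small length fill most of every much smaller ball. This turns \eqref{E:upper} into an equality.

\begin{lemma}\label{L:isom}
For every chart $(U,F)$ and a.e.\ $z\in U\cap Z$,
\begin{equation}\label{E:isom}
\|F(y)-F(z)\|_z=\sfd(y,z)+o(\sfd(y,z))\qquad\text{as }y\to z .
\end{equation}
\end{lemma}

\begin{proof}
Take $z\in U\cap Z$ satisfying \eqref{E:upper} and \eqref{E:Fubini}. Suppose that $\sfd_x$ is differentiable at $z$, and let $\gamma$ be any geodesic from $z$ to $x$. Since $\sfd_x$ is $1$-Lipschitz,
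\begin{equation}\label{E:along}
\sfd(\gamma_t,z)=\sfd_x(z)-\sfd_x(\gamma_t)\leq\|F(\gamma_t)-F(z)\|_z+o(t).
\end{equation}

Assume that \eqref{E:isom} fails. As $F$ is Lipschitz, there are $a,b\in(0,1)$ and points $y_j$, with $r_j:=\sfd(y_j,z)\to0$, such that
\[
\|F(y)-F(z)\|_z\leq(1-a)\,\sfd(y,z)\qquad\text{for all }y\in E_j:=B_{br_j}(y_j).
\]
We have $E_j\subset B_{2r_j}(z)$, and by doubling $\mm(E_j)\geq c\,\mm(B_{2r_j}(z))$ with $c>0$ independent of $j$.

Fix an admissible ball $\Omega=B_R(z)$ and put $t_j:=2r_j/R$. By \eqref{E:along}, for $\Pi_z$-a.e.\ $\gamma$ the point $\gamma_{t_j}$ belongs to $B_{2r_j}(z)\setminus E_j$ for all large $j$. Fatou's lemma, \eqref{E:coeff} and \eqref{E:MCP} give
\[
e^{-|K|R^2/6}\,\mm(B_R(z))\leq\liminf_{j\to\infty}t_j^{-N}\mm\big(B_{2r_j}(z)\setminus E_j\big)\leq(1-c)\,\theta(z)\,\omega_NR^N .
\]
Dividing by $\omega_NR^N$ and letting $R\to0$, we find $\theta(z)\leq(1-c)\theta(z)$. This is impossible, because $0<\theta(z)<\infty$.
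\end{proof}

\begin{proof}[Proof of Theorem \ref{T:rect}]
Fix a chart $(U,F)$ with $\mm(U\cap Z)>0$, and fix $\eta>0$. Apply Egorov's theorem to \eqref{E:isom} and Lusin's theorem to $z\mapsto(\|\cdot\|_z,\theta(z))$, and subdivide into sets of small diameter. Up to a null set, $U\cap Z$ becomes a countable disjoint union of compact sets $G$ of positive measure such that, for every $z\in G$,
\begin{equation}\label{E:pieces}
\begin{gathered}
F:G\to(\R^k,\|\cdot\|_z)\text{ is a $(1+\eta)$-bi-Lipschitz embedding},\\
\theta\leq(1+\eta)\,\theta(z)\text{ on }G.
\end{gathered}
\end{equation}
By the standard density theorems, $\mm\llcorner G$ is comparable to $\cH^N\llcorner G$. Hence $0<\cH^N(F(G))<\infty$. On the other hand $\cL^k(F(G))>0$ by \eqref{E:DMR}. Therefore $N=k$.

Since $\theta>0$, sets that are $\mm$-null are $\cH^N$-null. So $Z$ is countably $N$-rectifiable. The measure $\cH^N\llcorner G$ has density one a.e.\ on $G$ by Kirchheim's theorem \cite{Ki}, and it follows that $\mm\llcorner Z=\theta\,\cH^N\llcorner Z$.

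Almost every $z\in G$ is an $\mm$-density point of $G$ for which $F(z)$ is a Lebesgue density point of $F(G)$. By doubling, every point of $B_r(z)$ is then within $o(r)$ of $G$, and the same holds for $F(G)$ near $F(z)$. Using \eqref{E:pieces} for a sequence $\eta\to0$, we conclude that $(X,\sfd/r,z)$ converges to $(\R^N,\|\cdot\|_z,0)$ as $r\to0$.
\end{proof}

For $z\in U\cap Z$ let $\cL_z$ be the Hausdorff measure of $T_z:=(\R^N,\|\cdot\|_z)$. For a.e.\ such $z$, every $R>0$ and every non-negative $g\in C_c(\R^N)$, we have
\begin{equation}\label{E:blowup}
\limsup_{t\downarrow0}\frac1{t^N}\int_{B_{Rt}(z)}g\Big(\frac{F(y)-F(z)}t\Big)\,d\mm(y)\leq\theta(z)\int g\,d\cL_z .
\end{equation}
Indeed, if $z$ is a density point of a set $G$ as in \eqref{E:pieces}, then $\mm(B_{Rt}(z)\setminus G)=o(t^N)$ and $F_\sharp(\mm\llcorner G)\leq(1+\eta)^{N+1}\theta(z)\cL_z$. Now let $\eta\to0$.

\subsection{Laplacian comparison and Bishop's inequality}
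\emph{Until the end of the proof of Theorem \ref{T:RCD} we work under its hypotheses.} By Lemma \ref{L:lip} and Theorem \ref{T:rect}, $T_z$ is an $N$-dimensional euclidean space for a.e.\ $z$. We write $\langle\cdot,\cdot\rangle$ and $|\cdot|$ for its scalar product and norm, and $\nabla f(z)\in T_z$ for the vector representing $df(z)$. The product rule and the chain rule hold at points of differentiability.

Suppose that $c_x$ is differentiable at $z$. Then for \emph{every} geodesic $\gamma$ from $z$ to $x$,
\begin{equation}\label{E:first}
v_t:=\frac{F(\gamma_t)-F(z)}{t}\longrightarrow-\nabla c_x(z)\qquad\text{as }t\downarrow0 .
\end{equation}
To see this, put $\ell:=\sfd(x,z)$. We have $|\nabla c_x(z)|\leq\ell$ and $|v_t|\leq\ell+o(1)$. Moreover $\langle\nabla c_x(z),v_t\rangle\to-\ell^2$, because $c_x(\gamma_t)=(1-t)^2\ell^2/2$. Hence $|v_t+\nabla c_x(z)|^2\to0$.

We now differentiate \eqref{E:MCP} at its two ends. At $t=1$ this gives the Laplacian comparison, as in \cite{Gi15}.

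\begin{lemma}\label{L:Lap}
Let $\Omega$ be admissible and $x\in\Omega$. For every Lipschitz $f\geq0$ with compact support in $\Omega$,
\begin{equation}\label{E:Lap}
-\int\langle\nabla f,\nabla c_x\rangle\,d\mm\leq\int\Big(N-\frac K3\sfd_x^2\Big)f\,d\mm .
\end{equation}
In particular, there is a signed Radon measure $\Delta c_x$ on $\Omega$ such that $\int\langle\nabla f,\nabla c_x\rangle\,d\mm=-\int f\,d\Delta c_x$ for every Lipschitz $f$ with compact support in $\Omega$.
\end{lemma}

\begin{proof}
By \eqref{E:MCP},
\[
\int f(\gamma_{1-t})\,\varsigma_{1-t}(\ell(\gamma))\,d\Pi_x(\gamma)\leq\int f\,d\mm,
\]
with equality at $t=0$. By \eqref{E:first}, for $\Pi_x$-a.e.\ $\gamma$ the derivative of $t\mapsto f(\gamma_{1-t})$ at $0$ is $-\langle\nabla f,\nabla c_x\rangle(\gamma_1)$. We differentiate by dominated convergence and use \eqref{E:coeff}, obtaining \eqref{E:Lap}. The last assertion follows from the Riesz representation of positive functionals.
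\end{proof}

At $t=0$ we get a form of Bishop's inequality. In a manifold, $x\mapsto-\nabla c_x(z)$ is the inverse of the exponential map at $z$.

\begin{lemma}\label{L:Bishop}
Let $\Omega$ be admissible. For a.e.\ $z\in\Omega$ and every Borel function $g\geq0$ on $T_z$,
\[
\int_\Omega g\big(\nabla c_x(z)\big)\,e^{K\sfd^2(x,z)/6}\,d\mm(x)\leq\theta(z)\int g\,d\cL_z .
\]
\end{lemma}

\begin{proof}
Take $z$ satisfying \eqref{E:Fubini} and \eqref{E:blowup}, and $R>\mathrm{diam}(\Omega)$. It suffices to consider $g\in C_c(\R^N)$. By \eqref{E:MCP},
\[
\int g\Big(\frac{F(z)-F(\gamma_t)}t\Big)\frac{\varsigma_t(\ell(\gamma))}{t^N}\,d\Pi_z
\leq\frac1{t^N}\int_{B_{Rt}(z)}g\Big(\frac{F(z)-F(y)}t\Big)d\mm(y).
\]
Let $t\downarrow0$. On the left use Fatou's lemma, \eqref{E:first} and \eqref{E:coeff}; on the right use \eqref{E:blowup}.
\end{proof}

It follows that squared distance functions can serve as coordinates. Unlike the charts $F$, they have measures as Laplacians. For a map $u=(u^1,\dots,u^N)$ let $A_u$ be the matrix with entries $\langle\nabla u^i,\nabla u^l\rangle$.

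\begin{lemma}\label{L:coord}
Let $\Omega$ be admissible and $\beta\in(0,1)$. Up to a null set, $\Omega$ is a countable disjoint union of compact sets $G$, each with a Lipschitz map $u:\Omega\to\R^N$, such that:
\begin{enumerate}
\item every $\Delta u^i$ is a signed Radon measure on $\Omega$;
\item $(1-\beta)I\leq A_u\leq(1+\beta)I$ on $G$, and $\log\theta$ is bounded on $G$;
\item $u$ is injective on $G$, and $u_\sharp(\mm\llcorner G)=J\cL^N$ with $J\circ u\geq e^{-\beta}\theta$ a.e.\ on $G$ and $J$ bounded.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{L:Bishop}, for a.e.\ $z$ the image of $\mm\llcorner\Omega$ under $x\mapsto\nabla c_x(z)$ gives no mass to hyperplanes. So the vectors $\nabla c_{x_1}(z),\dots,\nabla c_{x_N}(z)$ form a basis for a.e.\ $(x_1,\dots,x_N)\in\Omega^N$. By Fubini's theorem we can fix one $N$-tuple for which they form a basis at a.e.\ $z\in\Omega$. Let $w:=(c_{x_1},\dots,c_{x_N})$. The linear map $A_w(z)^{-1/2}dw(z):T_z\to\R^N$ is an isometry, so \eqref{E:isom} gives
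\[
\big|A_w(z)^{-1/2}\big(w(y)-w(z)\big)\big|=\sfd(y,z)+o(\sfd(y,z)).
\]
Decompose $\Omega$ as in \eqref{E:pieces}, with $A_w$ almost constant on each piece. On a piece $G$ set $u:=A_w(z_0)^{-1/2}w$, for some $z_0\in G$. Then $u|_G$ is $(1+\eta)$-bi-Lipschitz, with $\eta$ as small as we wish. Since $\mm=\theta\,\cH^N$, this gives (2) and (3). Property (1) follows from Lemma \ref{L:Lap}.
\end{proof}

\subsection{An almost euclidean logarithmic Sobolev inequality}
In $\R^N$, the next inequality holds with $G=\R^N$, $\theta=1$ and no error terms, and it is then an equality for Gaussians of variance $2\tau$. It will be essential that the last error term is linear in $q$. We set $|\nabla q|^2/q:=0$ on $\{q=0\}$, where $\nabla q$ vanishes a.e.

\begin{proposition}\label{P:LSI}
Let $\Omega$ be admissible and $\eta>0$. There are a compact set $G\subset\Omega$, on which $\log\theta$ is bounded, and finite measures $\mathfrak n_\tau$, $\tau>0$, with
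\[
\mm(\Omega\setminus G)\leq\eta,\qquad\limsup_{\tau\downarrow0}\mathfrak n_\tau(X)\leq\eta,
\]
such that for every $\tau>0$ and every Lipschitz probability density $q$,
\begin{equation}\label{E:LSI}
\begin{split}
\int_G\Big(\log(q\theta)+\frac N2\log(4\pi\tau)&+N\Big)q\,d\mm\\
&\leq(1+\eta)\,\tau\int\frac{|\nabla q|^2}{q}\,d\mm+\eta+\int q\,d\mathfrak n_\tau .
\end{split}
\end{equation}
\end{proposition}

\begin{proof}
{\bf Step 1.} Choices.\\
Let $\beta\in(0,1/2)$ be small in terms of $\eta$ and $N$. Let $\sfg$ be the normalized restriction of $e^{-|y|^2/4}$ to a centred ball of $\R^N$, of radius $R$ so large that
\[
\int\sfg\log\sfg\leq-\frac N2\log(4\pi)-\frac N2+\beta .
\]
Note that $\int|y|^2\sfg\leq2N$. Put $\sfg_\tau(y):=\tau^{-N/2}\sfg(y/\sqrt\tau)$.

Take finitely many pairs $(G_j,u_j)$ from Lemma \ref{L:coord}, so that $G:=\bigcup_jG_j$ satisfies $\mm(\Omega\setminus G)\leq\eta$. Choose $\Lambda$ with $A_{u_j}\leq\Lambda^2I$ a.e.\ on $\Omega$ for all $j$. Finally choose Lipschitz functions $\zeta_j:X\to[0,1]$, with disjoint compact supports in $\Omega$, such that $\zeta_j=1$ on $G_j$ and
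\begin{equation}\label{E:collar}
\Lambda^2R^2\sum_j\int_{X\setminus G_j}\zeta_j\,d\mm\leq\beta .
\end{equation}

\smallskip
{\bf Step 2.} Transport in coordinates.\\
Fix $j$, and write $u:=u_j$ and $\zeta:=\zeta_j$. Let $f$ be the Lebesgue density of $u_\sharp(q\,\mm\llcorner G_j)$, and let $M_j\leq1$ be its mass. We may assume $M_j>0$. By the theorems of Brenier and McCann (see \cite{Mc}), there is a convex function $\Psi:\R^N\to\R$ with $|\nabla\Psi|\leq R\sqrt\tau$ whose gradient pushes $f$ forward to $M_j\sfg_\tau$, and
\[
f=M_j\,\sfg_\tau(\nabla\Psi)\det D^2\Psi\qquad\text{a.e.\ on }\{f>0\}.
\]
Here $D^2\Psi$ is the Alexandrov Hessian. We take logarithms and integrate against $f$. Since $\log\det D^2\Psi\leq\tr D^2\Psi-N$, $\log M_j\leq0$, and $f\circ u\geq e^{-\beta}q\theta$ on $G_j$, we get
\begin{equation}\label{E:MA}
\begin{split}
\int_{G_j}\Big(\log(q\theta)+\frac N2\log(4\pi\tau)&+N\Big)q\,d\mm\\
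&\leq\Big(2\beta-\frac N2\Big)M_j+\int f\,\tr D^2\Psi .
\end{split}
\end{equation}

\smallskip
{\bf Step 3.} Integration by parts in $X$.\\
Let $\Psi_k$ be standard mollifications of $\Psi$. They are convex and satisfy $|\nabla\Psi_k|\leq R\sqrt\tau$, and their first and second derivatives converge a.e.\ to $\nabla\Psi$ and $D^2\Psi$. Put $Y_k:=\sum_i\partial_i\Psi_k(u)\nabla u^i$.

The matrices $A_u$ and $D^2\Psi_k(u)$ are positive semidefinite on the whole of $\Omega$, so the trace of their product is non-negative also outside $G_j$. Therefore
\begin{align*}
(1-\beta)\int f\,\tr D^2\Psi_k
&\leq\int\zeta q\,\tr\big(A_u\,D^2\Psi_k(u)\big)\,d\mm\\
&=\sum_i\int\zeta q\,\big\langle\nabla(\partial_i\Psi_k\circ u),\nabla u^i\big\rangle\,d\mm\\
&=-\int\langle\nabla(\zeta q),Y_k\rangle\,d\mm-\sum_i\int\zeta q\,\partial_i\Psi_k(u)\,d\Delta u^i .
\end{align*}
We estimate $|\langle\nabla q,Y_k\rangle|\leq\tau|\nabla q|^2/q+q|Y_k|^2/(4\tau)$. On $G_j$ we have $|Y_k|^2\leq(1+\beta)|\nabla\Psi_k(u)|^2$, and on $\Omega$ we have $|Y_k|\leq\Lambda R\sqrt\tau$. Also $\int f|\nabla\Psi|^2\leq2N\tau M_j$. Letting $k\to\infty$, with Fatou's lemma on the left, we obtain
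\begin{equation}\label{E:ibp}
(1-\beta)\int f\,\tr D^2\Psi\leq\tau\int\zeta\frac{|\nabla q|^2}q\,d\mm+(1+\beta)\frac N2M_j+\int q\,d\mathfrak n_{j,\tau},
\end{equation}
where
\[
\mathfrak n_{j,\tau}:=\Lambda^2R^2\,\zeta\,\mm\llcorner(X\setminus G_j)+R\sqrt\tau\Big(\Lambda|\nabla\zeta|\,\mm+\zeta\sum_i|\Delta u^i|\Big).
\]

Insert \eqref{E:ibp} in \eqref{E:MA} and sum over $j$, using $\sum_j\zeta_j\leq1$ and $\sum_jM_j\leq1$. For small $\beta$ this gives \eqref{E:LSI} with $\mathfrak n_\tau:=2\sum_j\mathfrak n_{j,\tau}$. The bound on the mass of $\mathfrak n_\tau$ follows from \eqref{E:collar}.
\end{proof}

\section{Proof of the main results}\label{S:proof}

\subsection{Comparing the entropies of two marginals}
In the next proposition $\ve$ runs through a sequence tending to $0$, and all gradients are taken in the variable $z$.

\begin{proposition}\label{P:entropy}
Let $\Omega$ be admissible and let $B\subset\Omega$ be compact. Let $\nu=\sigma\,\mm$ be a probability measure on $B$ of finite entropy. Let $q_\ve(x,z)\geq0$ be continuous on $\supp\nu\times X$, and suppose that each $q_\ve(x,\cdot)$ is a Lipschitz probability density supported in $B$. Set
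\[
\pi_\ve:=q_\ve\,\nu\otimes\mm,\qquad\rho_\ve(z):=\int q_\ve(x,z)\,d\nu(x).
\]
Assume that $\rho_\ve\to\rho$ uniformly and that $\int\sfd^2\,d\pi_\ve\to W^2$. Assume also that, for some $L\geq0$ and some measurable vector fields $Y_\ve$, the quantities
\[
I_\ve:=\iint\frac{|\nabla q_\ve|^2}{q_\ve}\,d\mm\,d\nu,\qquad
V_\ve:=\int|\nabla c_x(z)-Y_\ve(z)|^2\,d\pi_\ve(x,z)
\]
satisfy $\limsup\ve I_\ve\leq L$ and $\limsup V_\ve/\ve\leq L$. Then
\begin{equation}\label{E:entropy}
e^{KW^2/(6N)}\,U_N(\nu)\leq\frac LN\,U_N(\rho\,\mm).
\end{equation}
\end{proposition}

\begin{proof}
Fix $\lambda,\eta>0$, take $G$ and $\mathfrak n_\tau$ from Proposition \ref{P:LSI}, and put
\[
\tau:=\frac{\ve}{2\lambda},\qquad\tau':=\frac{\lambda\ve}2 .
\]
Apply \eqref{E:LSI} to $q_\ve(x,\cdot)$ and integrate with respect to $\nu$:
\begin{equation}\label{E:above}
\int_{X\times G}\Big(\log(q_\ve\theta)+\frac N2\log(4\pi\tau)+N\Big)d\pi_\ve
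\leq(1+\eta)\tau I_\ve+\eta+\int\rho_\ve\,d\mathfrak n_\tau .
\end{equation}
Here and below, $\theta$ and $\rho_\ve$ are evaluated at $z$, and $\sigma$ at $x$.

If $\rho_\ve(z)>0$, then $k_z(x):=q_\ve(x,z)\sigma(x)/\rho_\ve(z)$ is a probability density on $\Omega$. Let
\[
H_z(x):=-\frac{|\nabla c_x(z)-Y_\ve(z)|^2}{4\tau'}+\frac K6\sfd^2(x,z).
\]
Jensen's inequality and Lemma \ref{L:Bishop} give, for a.e.\ such $z$,
\[
\int(H_z-\log k_z)\,k_z\,d\mm\leq\log\int_\Omega e^{H_z}\,d\mm\leq\log\theta(z)+\frac N2\log(4\pi\tau').
\]
Multiply by $\rho_\ve(z)$ and integrate over $G$:
\begin{equation}\label{E:below}
\int_{X\times G}\Big(\log\frac{\rho_\ve}{\sigma}+\frac K6\sfd^2-\log(q_\ve\theta)-\frac N2\log(4\pi\tau')\Big)d\pi_\ve\leq\frac{V_\ve}{4\tau'} .
\end{equation}
All terms are integrable, since $q_\ve$ and $\rho_\ve$ are bounded, $\log\theta$ is bounded on $G$, and $\log\sigma\in L^1(\nu)$.

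When we add \eqref{E:above} and \eqref{E:below}, the terms containing $q_\ve$, $\theta$ and $\log\ve$ cancel. We are left with
\begin{multline*}
\int_{X\times G}\Big(\log\frac{\rho_\ve}{\sigma}+\frac K6\sfd^2+N-N\log\lambda\Big)d\pi_\ve\\
\leq\frac{(1+\eta)\,\ve I_\ve+V_\ve/\ve}{2\lambda}+\eta+\mathfrak n_\tau(X)\sup\rho_\ve .
\end{multline*}
The integral of the same function over $X\times(\Omega\setminus G)$ tends to $0$ with $\eta$, uniformly in $\ve$. Indeed, this set has $\pi_\ve$-measure at most $\eta\sup\rho_\ve$, the functions $\rho_\ve\log\rho_\ve$ are uniformly bounded, and the first marginal of $\pi_\ve$ is always $\nu$. Letting $\ve\to0$ and then $\eta\to0$, we find
\[
\Ent(\rho\,\mm)-\Ent(\nu)+\frac K6W^2\leq\frac L\lambda+N\log\lambda-N\qquad\text{for all }\lambda>0 .
\]
The left-hand side is finite, so $L>0$. The choice $\lambda=L/N$ gives \eqref{E:entropy}.
\end{proof}

\subsection{The midpoint inequality}

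\begin{proposition}\label{P:mid}
Let $\Omega=B_{5r}(o)$ be admissible. Let $\nu_0,\nu_1$ be probability measures of finite entropy supported in $\overline{B_r(o)}$, and put $D:=W_2(\nu_0,\nu_1)$. Then every $W_2$-midpoint $\mu$ of $\nu_0$ and $\nu_1$ satisfies
\begin{equation}\label{E:mid}
e^{KD^2/(24N)}\;\frac{U_N(\nu_0)+U_N(\nu_1)}2\leq\Big(1-\frac{KD^2}{12N}\Big)U_N(\mu).
\end{equation}
\end{proposition}

\begin{proof}
Let $B:=\overline{B_{4r}(o)}$. Let $\chi:X\to[0,1]$ be Lipschitz, supported in $B$, and equal to $1$ on $B_{3r}(o)$. Fix a Lipschitz function $h$, which will serve to select a midpoint. We use two small parameters $\ve,\delta>0$ and put $s:=\delta^{2/3}$. Constants $C$ do not depend on $\ve$ or $\delta$.

\smallskip
{\bf Step 1.} A regularized midpoint.\\
Given continuous functions $\psi_i$ on $S_i:=\supp\nu_i$, for $i=0,1$, define
\begin{gather*}
\f_i(z):=-\ve\log\int e^{(\psi_i(x)-c_x(z))/\ve}\,d\nu_i(x),\qquad\Phi:=\f_0+\f_1+sh,\\
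\rho:=\frac{\chi^2e^{-\Phi/\delta}}{\int\chi^2e^{-\Phi/\delta}\,d\mm},\qquad
q_i(x,z):=e^{(\f_i(z)+\psi_i(x)-c_x(z))/\ve}\rho(z).
\end{gather*}
By construction $\int q_i(x,z)\,d\nu_i(x)=\rho(z)$. We claim that $\psi_0,\psi_1$ can be chosen so that also
\begin{equation}\label{E:marg}
\int q_i(x,z)\,d\mm(z)=1\qquad\text{for all }x\in S_i .
\end{equation}
On $\Omega\times\Omega$ the function $c_x(z)$ is $10r$-Lipschitz in each variable. Hence $\f_i$ is $10r$-Lipschitz on $\Omega$, and so is
\[
\tilde\psi_i(x):=-\ve\log\int e^{(\f_i(z)-c_x(z))/\ve}\rho(z)\,d\mm(z).
\]
Consider the pairs $(\psi_0,\psi_1)$ of $10r$-Lipschitz functions with $\int\psi_i\,d\nu_i=0$. They form a compact convex subset of $C(S_0)\times C(S_1)$, which is mapped continuously into itself by $(\psi_i)\mapsto(\tilde\psi_i-\int\tilde\psi_i\,d\nu_i)$. By Schauder's theorem there is a fixed point. For this pair the left-hand side of \eqref{E:marg} does not depend on $x$, and its $\nu_i$-integral is $1$. This proves the claim.

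We fix this pair and put $\pi_i:=q_i\,\nu_i\otimes\mm$, a coupling of $\nu_i$ and $\rho\,\mm$.

\smallskip
{\bf Step 2.} Concentration of $\rho$.\\
If $\sfd(z,o)\geq5r/2$, then $c_x(z)-c_x(o)\geq5r^2/8$ for all $x\in S_i$, and so $\f_i(z)-\f_i(o)\geq5r^2/8$. For small $\delta$ it follows that
\[
\Phi\geq\Phi(o)+r^2\qquad\text{on }B\setminus B_{5r/2}(o).
\]
Thus $\Phi_*:=\min_B\Phi$ is attained at a point $z_*\in B_{5r/2}(o)$. On $B_\delta(z_*)$ we have $\chi=1$ and $\Phi\leq\Phi_*+C\delta$, and $\mm(B_\delta(z_*))\geq\delta^N/C$ by \eqref{E:BG}. Consequently
\[
\rho\leq C\delta^{-N}\chi^2e^{-(\Phi-\Phi_*)/\delta}.
\]
This implies
\begin{equation}\label{E:conc}
\int_{\{\chi>0\}}\frac{|\nabla\chi|^2}{\chi^2}\rho\,d\mm\leq C,\qquad
\int\Phi\,\rho\,d\mm\leq\Phi_*+C\delta\log\frac1\delta .
\end{equation}
For the first bound, note that $\Phi-\Phi_*\geq r^2$ where $\nabla\chi\neq0$. For the second, note that $\rho\leq C\delta$ where $\Phi-\Phi_*\geq(N+1)\delta\log(1/\delta)$.

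\smallskip
{\bf Step 3.} The variance estimate.\\
By \eqref{E:Fubini} and dominated convergence, for a.e.\ $z$ we have
\[
\rho(z)\nabla\f_i(z)=\int\nabla c_x(z)\,q_i(x,z)\,d\nu_i(x).
\]
In other words, $\nabla c_x-\nabla\f_i$ has conditional mean zero under $\pi_i$, given $z$. Moreover, on $\{\rho>0\}$,
\[
\nabla\log q_i=\nabla\log\rho-\frac{\nabla c_x-\nabla\f_i}{\ve}.
\]
Setting $V_i:=\int|\nabla c_x-\nabla\f_i|^2\,d\pi_i$, we deduce the two identities
\begin{align}
\iint\frac{|\nabla q_i|^2}{q_i}\,d\mm\,d\nu_i&=\frac{V_i}{\ve^2}+\int\frac{|\nabla\rho|^2}\rho\,d\mm,\label{E:Fisher}\\
-\iint\langle\nabla q_i,\nabla c_x\rangle\,d\mm\,d\nu_i&=\frac{V_i}\ve-\int\langle\nabla\rho,\nabla\f_i\rangle\,d\mm .\label{E:var}
\end{align}
By \eqref{E:Lap} with $f=q_i(x,\cdot)$, the left-hand side of \eqref{E:var} is at most $N-\frac K3\int\sfd^2\,d\pi_i$.

Next we bound the sum over $i$ of the last integral in \eqref{E:var}. By the definition of $\rho$,
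\[
\nabla(\f_0+\f_1)=-\delta\,\nabla\log\rho+E,\qquad E:=2\delta\frac{\nabla\chi}\chi-s\nabla h .
\]
Young's inequality and \eqref{E:conc} yield
\[
\int\langle\nabla\rho,\nabla(\f_0+\f_1)\rangle\,d\mm\leq\frac1{4\delta}\int|E|^2\rho\,d\mm\leq C\Big(\delta+\frac{s^2}\delta\Big)\leq C\delta^{1/3}.
\]
Therefore
\begin{equation}\label{E:sum}
\frac{V_0+V_1}\ve\leq2N-\frac K3\sum_{i}\int\sfd^2\,d\pi_i+C\delta^{1/3}.
\end{equation}

\smallskip
{\bf Step 4.} The limit $\ve\to0$.\\
Keep $\delta$ fixed. The functions $\psi_i$, $\f_i|_B$ and $\sqrt\rho$ are bounded and Lipschitz uniformly in $\ve$. In particular the last integral in \eqref{E:Fisher} stays bounded. Along a sequence $\ve\to0$ these functions converge uniformly, the couplings $\pi_i$ converge weakly, and $V_i/\ve\to L_i<\infty$. We keep the same symbols for the limits and put $\mu_\delta:=\rho\,\mm$.

The limits satisfy $\f_i(z)+\psi_i(x)\leq c_x(z)$ on $S_i\times B$. Otherwise, for some $z$, the integrals $\int e^{(\f_i+\psi_i-c_x)/\ve}d\nu_i$, which equal $1$, would diverge. Equality holds on $\supp\pi_i$, because $q_i\to0$ locally uniformly where the inequality is strict. So $\pi_i$ is an optimal coupling. Writing $D_i:=W_2(\nu_i,\mu_\delta)$ and recalling that $\int\psi_i\,d\nu_i=0$, we have
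\begin{equation}\label{E:dual}
\int\f_i\,d\mu_\delta=\tfrac12D_i^2,\qquad
\int\f_i\,d\mu'\leq\tfrac12W_2^2(\nu_i,\mu')
\end{equation}
for every probability measure $\mu'$ on $B$.

By \eqref{E:Fisher}, Proposition \ref{P:entropy} applies to each $i$, with $L=L_i$, $W=D_i$, and with the gradients of the approximating functions $\f_i$ as vector fields. Adding the two inequalities and using \eqref{E:sum}, we get
\begin{equation}\label{E:delta}
\sum_ie^{KD_i^2/(6N)}U_N(\nu_i)\leq\Big(2-\frac{K(D_0^2+D_1^2)}{3N}+C\delta^{1/3}\Big)U_N(\mu_\delta).
\end{equation}

\smallskip
{\bf Step 5.} The limit $\delta\to0$.\\
Let $\mu'$ be any midpoint of $\nu_0$ and $\nu_1$; it is supported in $\overline{B_{2r}(o)}$. Since $\Phi_*\leq\int\Phi\,d\mu'$, the estimates \eqref{E:conc} and \eqref{E:dual} give
\[
\frac{D_0^2+D_1^2}2+s\int h\,d\mu_\delta\leq\frac{D^2}4+s\int h\,d\mu'+C\delta\log\frac1\delta .
\]
On the other hand $D_0+D_1\geq D$, so $(D_0^2+D_1^2)/2\geq D^2/4$. It follows that $D_0,D_1\to D/2$ as $\delta\to0$, and that
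\[
\int h\,d\mu_\delta\leq\int h\,d\mu'+C\delta^{1/3}\log\frac1\delta .
\]
Any weak limit point $\mu^h$ of $\mu_\delta$ is therefore a midpoint, and it minimizes $\int h\,d\mu$ among all midpoints. As $U_N$ is bounded on the measures supported in $B$, \eqref{E:delta} forces $1-KD^2/(12N)>0$. As $U_N$ is upper semicontinuous, $\mu^h$ satisfies \eqref{E:mid}.

Finally, let $\mathcal C$ be the set of midpoints satisfying \eqref{E:mid}. It is non-empty, convex and weakly compact, since \eqref{E:mid} is an upper bound on the entropy. Suppose that some midpoint $\mu'$ is not in $\mathcal C$. By the Hahn--Banach theorem and uniform approximation, there is a Lipschitz $h$ with $\int h\,d\mu'<\min_{\mu\in\mathcal C}\int h\,d\mu$. This contradicts the minimality of $\mu^h\in\mathcal C$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{T:RCD}]
Let $B_{5r}(o)$ be admissible. Let $(\mu_t)$ be a $W_2$-geodesic of length $D$ whose endpoints have finite entropy and are supported in $B_{r/2}(o)$. All the measures $\mu_t$ are supported in $\overline{B_r(o)}$. So Proposition \ref{P:mid} applies to $\mu_{t-b}$, $\mu_{t+b}$ and their midpoint $\mu_t$, provided the first two have finite entropy. With $a(t):=U_N(\mu_t)$, it gives
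\begin{equation}\label{E:a}
\frac{a(t-b)+a(t+b)}2\leq e^{-KD^2b^2/(6N)}\Big(1-\frac{KD^2b^2}{3N}\Big)a(t).
\end{equation}

The factor multiplying $a(t)$ is at most $e^{-KD^2b^2/(2N)}$. By the inequality of arithmetic and geometric means, the function $t\mapsto\Ent(\mu_t)-KD^2t^2/2$ is then midpoint convex, with values in $(-\infty,+\infty]$. It is also lower semicontinuous and finite at $0$ and $1$. Hence it is convex, finite and continuous on $[0,1]$. So $a$ is positive and continuous, and \eqref{E:a} holds whenever $t\pm b\in[0,1]$. Expanding in $b$, we get
\[
\frac{a(t+b)+a(t-b)-2a(t)}{b^2}\leq-\frac KND^2a(t)+O(b^2),
\]
uniformly in $t$. Letting $b\to0$ gives \eqref{E:CDe}. By Theorem \ref{T:EKS}, the space is $\RCD(K,N)$.

The last assertion is now the theorem of Brena--Gigli--Honda--Zhu \cite{BGHZ}: in an $\RCD(K,N)$ space with $\theta<\infty$ a.e., $\mm$ is a constant multiple of $\cH^N$.
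\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Both conditions imply $\MCP_{loc}(K,N)$; for (2) see \cite{Ra}. A locally finite Hausdorff measure has upper density at most $1$ almost everywhere, so $\theta\leq1$ a.e. By the proof of Theorem \ref{T:rect}, the unique tangent cone at a.e.\ $z$ is $T_z$. By Lemma \ref{L:lip}, the condition on tangent cones in (1) is therefore equivalent to infinitesimal Hilbertianity. Thus (2) implies (1), and (1) implies (2) by Theorem \ref{T:RCD}.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{C:cons} and \ref{C:Alex}]
In Corollary \ref{C:cons}, Theorem \ref{T:main} shows that $X$ is a non-collapsed $\RCD(K,N)$ space in the sense of \cite{DPG}. Then (1) follows from \cite{Ra} and \cite{KM}, and (2) from \cite{CM17} and \cite{Gi13}. Since $\theta\leq1$ at every point of such a space \cite{DPG}, (3) is \cite[Corollary 1.6]{CM20}. Corollary \ref{C:Alex} follows from Theorem \ref{T:main}, \cite{BGP} and \cite{Ra}.
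\end{proof}

\end{document}
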